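# On the polynomial rigidity of hyperbolic 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** A homotopy equivalence between triangulated closed orientable hyperbolic 3-manifolds can be described on fundamental groups, together with its inverse, by straight-line programs of size polynomial in the number of tetrahedra. It follows that the homeomorphism problem for these manifolds and the equivalence problem for hyperbolic links can be solved in polynomial space. Under the generalized Riemann hypothesis, both lie in the second level of the polynomial hierarchy.

---

A basic task of 3-manifold topology is to tell whether two given manifolds are the same. For hyperbolic manifolds, rigidity turns this into a question about groups. Mostow [Mo] showed that an isomorphism between the fundamental groups of closed hyperbolic 3-manifolds comes from an isometry. Gabai [G1, G2] showed that a homotopy equivalence from an irreducible 3-manifold to a hyperbolic one deforms to a homeomorphism, unique up to isotopy, provided the target has a thick enough tube about a geodesic. Gabai, Meyerhoff and N. Thurston [GMT] removed the proviso.

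These theorems do not say how complicated the homeomorphism is in terms of given triangulations. The algorithms that look for it, due to Sela [Se], Manning [Ma], and Scott and Short [SS], came without time bounds. Kuperberg [K2] bounded the time by a tower of exponentials of fixed height. For closed hyperbolic manifolds triangulated with $t$ tetrahedra, Scull [Sc] obtained the bound $2^{2^{t^{O(t)}}}$, which is the best we know of. We show that the homeomorphism always has a description of polynomial size.

Triangulations are simplicial; a face-pairing becomes simplicial after two barycentric subdivisions. A triangulation $T$ with a chosen maximal tree gives a presentation of $\pi_1(T)$, with a generator for each remaining edge and a relator for each triangle.

A *program over* a set $X$ is a list of lines, each of which is $1$, a letter of $X$, the inverse of an earlier line, or the product of two earlier lines. Its *size* is the number of lines, and it *computes* the values of its lines. A program of size $n$ produces words of length at most $2^n$. A $k$th power costs $O(\log(|k|+2))$ further lines.

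**Theorem 1.** *There is a polynomial $P$ for which the following hold.*

(i) *Let $f:M\to N$ be a homotopy equivalence from a closed 3-manifold to a closed orientable hyperbolic 3-manifold. Let $T,T'$ be triangulations of $M,N$ with at most $t$ tetrahedra each. After composing $f_*$ with an inner automorphism, the images of the generators of $\pi_1(T)$ are computed by a program of size at most $P(t)$ over the generators of $\pi_1(T')$. The same is true of the inverse isomorphism.*

(ii) *Given two closed orientable hyperbolic 3-manifolds, each triangulated with at most $t$ tetrahedra, one can decide whether they are homeomorphic in space $P(t)$, and hence in time $2^{O(P(t))}$. Under the generalized Riemann hypothesis (GRH), this problem is in $\Sigma_2^p$.*

(iii) *Given diagrams of hyperbolic links $L,L'$, one can decide in polynomial space whether the pairs $(S^3,L)$ and $(S^3,L')$ are homeomorphic. Under GRH, this problem is in $\Sigma_2^p$.*

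*Remarks.* (i) By [GMT], the outer class of $f_*$ determines a homeomorphism up to isotopy. So every isotopy class of homeomorphisms between closed orientable hyperbolic 3-manifolds has a name of polynomial length. No hypothesis is made on the injectivity radius or on the shapes of the tetrahedra.

(ii) For arbitrary links, the bound of Coward and Lackenby [CL] on Reidemeister moves is a tower of exponentials whose height grows with the crossing number. See [La] for a survey of these decision problems.

(iii) We do not show that the problem is in NP; see Remark 15. In parts (ii) and (iii) the inputs are assumed to be hyperbolic, as in [Sc]. We do not treat the recognition of hyperbolicity or the other geometries.

(iv) Several ideas are borrowed. The area of a straightened complex was exploited by Cooper [Co] and by Delzant and Potyagailo [DP]. Proposition 8 is a weighted form of Stallings folding [St]. A diameter bound like that of Proposition 9(a) is due to White [Wh]. Lemma 10 uses tracks in the sense of Dunwoody [Du]. Proposition 11 follows the compression of solutions of word equations by Plandowski and Rytter [PR]; see also [KP]. Real algebraic bounds on the holonomy appear in [Sc], and Koiran's theorem was applied to knot groups in [K1].

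The proof of Theorem 1 recovers as much as possible of the following situation.

**Example 2.** Suppose that $T$ is a geodesic triangulation of $N$ with edges of bounded length, and that the injectivity radius is bounded below. Let $S$ be a generating set represented by loops of length $O(t)$. A loop of $S$ crosses few triangles, and the list of these triangles spells it as a short word in the generators of $T$. Conversely each generator of $T$ is a short loop, and so a short word in $S$. Any two such triangulations can be compared through $S$.

If an arbitrary triangulation is pulled straight, its tetrahedra overlap with signs, and we can bound its edge lengths only exponentially. But each triangle still has area less than $\pi$. This will keep the loops of $S$ from crossing many triangles. The thinness of the triangles will force the long edges to be repetitive, and hence compressible.

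Until the proof of Theorem 1(i) is complete, $M,N,T,t$ are as in that statement. We identify $\pi_1(T)$ with $\Gamma=\pi_1(N)$ by $f_*$. Thus $\Gamma$ acts on the universal cover $\widetilde T$ and on $\mathbb H^3$. Let $X$ be the generating set given by $T$, so $|X|\le 6t$. The letter $C$ denotes a universal constant and $P=P(t)$ a universal polynomial. Both may change from one occurrence to the next.

**Definition 3.** Fix a lift of the maximal tree. Give a vertex $v$ of $\widetilde T$ the *label* $\lambda(v)=g$ if it lies in the $g$-translate of this lift. The labels of adjacent vertices differ on the right by an element of $X^{\pm1}\cup\{1\}$.

Label each tetrahedron $\Delta$ by one of its vertices, equivariantly. The *offset* of two tetrahedra is
$$[\Delta,\Delta']=\lambda(\Delta)^{-1}\lambda(\Delta').$$
Offsets are $\Gamma$-invariant and satisfy $[\Delta,\Delta'][\Delta',\Delta'']=[\Delta,\Delta'']$. Tetrahedra with a common face have an offset of $X$-length at most 2.

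The function $z\mapsto\sum_{x\in X}d(z,xz)$ on $\mathbb H^3$ is proper, since $\Gamma$ fixes no point at infinity. Let $o$ be a minimum. The *straight map* $F:\widetilde T\to\mathbb H^3$ sends a vertex $v$ to $\lambda(v)o$. It is extended over simplices by normalized convex combinations in the hyperboloid model.

The map $F$ is equivariant and covers a map homotopic to $f$. We orient $M$ so that its degree is 1. Straight tetrahedra have bounded volume, so $\operatorname{Vol}(N)\le Ct$. Since the gradient vanishes at $o$, we have the following *balancing condition*.

> For each $g\in\Gamma$, consider the edges that issue from vertices labelled $g$ and are not collapsed by $F$. The unit tangent vectors of their images at $go$ sum to zero.

**Lemma 4.** (a) *The image under $F$ of every edge has length at most $2^P$.*

(b) *If $c\ne1$ and $c^k$ is conjugate to a word of length $n$ in $X$, then $|k|\le n2^P$.*

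*Proof.* The holonomy of $N$ lifts to $SL_2(\mathbb C)$ [Cu]. The set $\operatorname{Hom}(\Gamma,SL_2(\mathbb C))$ is defined by $O(t)$ real polynomials in $O(t)$ variables, of degree at most 3 and with bounded integer coefficients. The conjugacy class of the lifted holonomy is connected. It is closed by irreducibility and open by local rigidity [We]. So it is a connected component.

Every component of such a real algebraic set contains a point whose coordinates lie in a number field of degree at most $2^P$ and have absolute logarithmic height $h\le2^P$ ([GV]; see also [BPR, Chapters 12 and 13]). Let $\rho$ be such a conjugate of the holonomy.

An algebraic number of degree $D$ and height $h$ has modulus at most $e^{Dh}$. The matrices $\rho(x)$ therefore move the standard point of $\mathbb H^3$ by at most $2^P$. Part (a) follows from the minimality of $o$.

The eigenvalues of a word of length $n$ in these matrices have height at most $n2^P$. An eigenvalue $\zeta$ of $\rho(c)$ has degree $D\le2^P$, and it is not a root of unity because $c$ is loxodromic. By [BlM], $h(\zeta)\ge 1/(CD^3)$. Since $h(\zeta^k)=|k|h(\zeta)$, part (b) follows. ∎

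We next choose generators that depend only on the geometry of $N$. By the Margulis lemma [Th] there is a universal $\varepsilon>0$, and a family of open embedded tubes about closed geodesics in $N$, with these properties:

- each tube has radius at least 1;
- distinct lifts of tubes are at distance at least 1 in $\mathbb H^3$;
- the injectivity radius is at least $\varepsilon$ on the complement $N_0$ of the tubes.

Let $\Theta\subset\mathbb H^3$ be the preimage of $N_0$. It is connected.

**Lemma 5.** *There are a point $b\in\Theta$, a generating set $S$ of $\Gamma$ with $|S|\le Ct$, and an equivariant function $z\mapsto\gamma_z$ from $\Theta$ to $\Gamma$ with $\gamma_b=1$, all depending only on $N$, such that:*

(a) *for each $s\in S$ there are points $b=p_0,\dots,p_m=sb$ of $\Theta$ with $2\le m\le Ct$ and $d(p_i,p_{i+1})\le1$;*

(b) *if $z,z'$ are joined by a path of length $r$ in $\Theta$, then $\gamma_z^{-1}\gamma_{z'}$ has $S$-length at most $2r+1$;*

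(c) $d(z,\gamma_zb)\le Ct$.

*Proof.* A maximal $1/4$-separated subset of $N_0$ has at most $Ct$ points. Join two points of its preimage when they are at distance at most 1. The resulting graph is connected and has bounded valence, and $\Gamma$ acts freely on it.

Lift a maximal tree of the quotient graph, and let $b$ be a vertex of the lift. Let $S$ be the generators given by the remaining edges. Choose $\gamma_z$ equivariantly, with $\gamma_b=1$, so that $z$ is within $1/4$ of a vertex of the $\gamma_z$-translate of the tree. Then (a) and (c) are immediate. For (b), divide the path into pieces of length at most $1/2$ and follow nearby vertices. ∎

**Proposition 6.** *There are a number $K\le Ct^3$, a point $y\in B(b,1)$ lying on the image of no triangle, and paths $\sigma_s$ from $y$ to $sy$ for $s\in S$, such that:*

(a) *the set $\Omega$ of tetrahedra of $\widetilde T$ whose images contain $y$ has at most $K$ elements;*

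(b) *each $\sigma_s$ meets the images of at most $K$ triangles of $\widetilde T$.*

*Proof.* If $p\in\Theta$, then $B(p,2)$ contains at most $C$ points of any $\Gamma$-orbit. A straight triangle has area less than $\pi$, and a straight tetrahedron has bounded volume. So inside $B(p,2)$ the images of all triangles have total area at most $Ct$, and those of all tetrahedra have total volume at most $Ct$, counted with multiplicity.

Choose $y$ uniformly at random in $B(b,1)$. The expected size of $\Omega$ is then at most $Ct$. For $s\in S$ take the points $p_i$ of Lemma 5(a). Put $y_0=y$ and $y_m=sy$, and choose the other $y_i$ independently and uniformly in $B(p_i,1)$. Let $\sigma_s$ be the broken geodesic through the $y_i$.

Consecutive points $y_i,y_{i+1}$ are independent, and the segment between them lies in $B(p_i,2)$. The law of the complete geodesic through them is at most $C$ times the invariant measure on geodesics. By Crofton's formula [Sa], the segment meets a planar set $E$ with probability at most $C\operatorname{Area}(E\cap B(p_i,2))$.

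Each segment therefore meets at most $Ct$ triangles on average, and there are at most $Ct^2$ segments in all. Some choice satisfies (a) and (b). ∎

Give $\Delta\in\Omega$ the *weight* $w(\Delta)=\pm1$ according to whether $F$ preserves its orientation. The weights sum to the degree, which is 1. The tetrahedra over $sy$ form the set $s\Omega$, and their weights are $w(s\Delta)=w(\Delta)$.

Let $\approx_s$ be the equivalence relation on tetrahedra generated by sharing a triangle whose image meets $\sigma_s$. A class $Z$ has at most $K+1$ members, so offsets within $Z$ have $X$-length at most $2K$. The image of the boundary of the chain $\sum_{\Delta\in Z}\Delta$ misses $\sigma_s$. This chain thus has the same local degree at both ends of $\sigma_s$:
$$w(Z\cap\Omega)=w(Z\cap s\Omega).\tag{1}$$

**Definition 7.** Let $\mathcal P$ be a partition of $\Omega$. An *$s$-cluster* is a class of the equivalence relation on the disjoint union $\Omega\sqcup s\Omega$ generated by $\mathcal P$, $s\mathcal P$ and $\approx_s$. Call $\mathcal P$ *stable* if, for every $s\in S$, each $s$-cluster contains at most one class of $\mathcal P$ and at most one class of $s\mathcal P$.

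A program over $X$ *knows* $\mathcal P$ if it computes the offset of every pair of tetrahedra in a common class.

**Proposition 8.** (a) *If a program knows $\mathcal P$, then after adding at most $P$ lines it knows a stable partition coarser than $\mathcal P$.*

(b) *Let $\mathcal P$ be stable. Let $\mathcal Q$ be its set of classes of nonzero total weight, and choose $\Delta_A\in A$ for each $A\in\mathcal Q$. Then $\mathcal Q$ is nonempty, and the free group $\mathbb F(S)$ acts on it on the right with the following property. If $u\in\mathbb F(S)$ is computed by a program of size $m$ over $S$, then all the elements*
$$\tau(A,u)=[\Delta_A,u\Delta_{Au}],\qquad A\in\mathcal Q,$$
*can be computed by adding at most $mP$ lines to any program that knows $\mathcal P$.*

*Proof.* Two members of an $s$-cluster are joined by a chain of at most $2K$ steps. The offset of each step is either already computed or of $X$-length at most $2K$. Their offset therefore costs at most $CK^2$ lines.

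(a) Suppose that an $s$-cluster contains distinct classes $A,B$, or distinct classes $sA,sB$. Since offsets are invariant, in both cases we obtain the offset of a member of $A$ and a member of $B$. Merge $A$ and $B$, and compute all offsets in the new class with $CK^2$ more lines. There are fewer than $K$ merges.

(b) The set $\mathcal Q$ is nonempty because the total weight is 1. By (1), the two sides of an $s$-cluster have equal weight. So the cluster containing $A\in\mathcal Q$ contains exactly one class $sB$, and $w(B)=w(A)$. The same holds with the two sides exchanged. Thus $As=B$ defines a permutation of $\mathcal Q$, and these permutations define the action.

Each $\tau(A,s)$ is an offset within a cluster. Moreover
$$\tau(A,uu')=\tau(A,u)\,\tau(Au,u'),\qquad \tau(A,u^{-1})=\tau(Au^{-1},u)^{-1}.$$
Use these identities to run the program for $u$ for all $A\in\mathcal Q$ at once. ∎

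This already controls the Margulis tubes. Call an element of $\Gamma$ or $\mathbb F(S)$ *cheap* if it is computed by a program of size at most $P$ over $S$.

**Proposition 9.** (a) *$N$ has diameter at most $P$ and injectivity radius at least $2^{-P}$.*

(b) *Given a polynomial $Q$, every $\gamma\in\Gamma$ with $d(b,\gamma b)\le Q(t)$ is cheap, with a bound depending on $Q$.*

(c) *The kernel of $\mathbb F(S)\to\Gamma$ is normally generated by cheap elements.*

*Proof.* (a) Let $V$ be one of the tubes, with radius $R$ and core length $\ell$. Its boundary is a flat torus of area
$$2\pi\ell\sinh R\cosh R=2\coth R\cdot\operatorname{Vol}(V)\le Ct.$$
Essential loops on this torus have length at least $\min(2\varepsilon,2\pi\sinh1)$. Hence the area is at least $1/C$, the diameter is at most $Ct$, and there is a basis $\alpha,\beta$ of $\pi_1(\partial V)$ of lengths at most $Ct$.

Let $\widetilde V$ be a lift with stabilizer $\langle c\rangle$. The loops $\alpha,\beta$ represent $c^i,c^j$ with $\gcd(i,j)=1$. For $z\in\partial\widetilde V$ put $c_z=\gamma_z^{-1}c\gamma_z$. By Lemma 5(b), $c_z^i$ and $c_z^j$ have $S$-length at most $Ct$.

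Apply Proposition 8 to the partition into singletons. Let $u$ be a word of length at most $Ct$ for $c_z^i$, and let $A\in\mathcal Q$. Then $Au^k=A$ for some $1\le k\le K$, and
$$\tau(A,u^k)=\lambda(\Delta_A)^{-1}c_z^{ik}\lambda(\Delta_A)$$
is computed by a program of size $P$ over $X$. So $c^{ik}$ is conjugate to a word of length at most $2^P$ in $X$. Lemma 4(b) gives $|i|\le2^P$, and likewise $|j|\le2^P$.

The meridian is $\pm(j\alpha-i\beta)$, so $2\pi\sinh R\le2^P$ and $R\le P$. The lower bound on area now gives $\ell\ge2^{-P}$. Together with Lemma 5(c), this proves (a). Writing 1 as an integer combination of $i$ and $j$ with coefficients at most $2^P$ shows also that every $c_z$ is cheap.

(b) The geodesic from $b$ to $\gamma b$ consists of arcs in $\Theta$ and at most $Q(t)+1$ arcs in lifts of tubes. The element $\gamma$ is the product of the elements $\gamma_z^{-1}\gamma_{z'}$, where $z,z'$ are the ends of these arcs. Lemma 5(b) handles the arcs in $\Theta$.

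For an arc in $\widetilde V$, choose $n$ so that $c^nz$ is joined to $z'$ by a path of length at most $Ct$ on $\partial\widetilde V$. Then $|n|\ell\le Q(t)+Ct$, so $\log(|n|+2)$ is polynomially bounded. The element $\gamma_z^{-1}\gamma_{z'}$ is $c_z^n$ times a word of length at most $Ct$. It is therefore cheap.

(c) Choose $D\le P$ larger than the diameter of $N$ and than every $d(b,sb)$. The group $\Gamma$ is presented by the elements $\gamma$ with $d(b,\gamma b)<2D$, subject to the relations $\gamma\gamma'=\gamma''$ that hold among them [BH, Theorem I.8.10]. By (b), each such $\gamma$ has a cheap representative $u_\gamma\in\mathbb F(S)$. The words $u_\gamma u_{\gamma'}u_{\gamma''}^{-1}$ and $s^{-1}u_s$ normally generate the kernel. ∎

We turn to the long edges. In a geodesic triangle with vertices $v,v',v''$, put
$$a=\tfrac12\bigl(d(v,v')+d(v,v'')-d(v',v'')\bigr).$$
The *contact points* on the two sides through $v$ are the points at distance $a$ from $v$. Each side has one contact point. The following standard facts hold for degenerate triangles too.

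> **(2)** Let $p,p'$ lie on the two sides through $v$, at the same distance $r<a-\varrho$ from $v$. Then $d(p,p')\le2e^{-\varrho}$, and $p$ is at distance more than $\varrho$ from the third side.

Indeed, the contact points are less than 1 apart, and $\sinh(d(p,p')/2)$ is proportional to $\sinh r$. The third side is at distance at least $a$ from $v$.

The *special points* of an edge $e$ of $\widetilde T$ are the ends of $F(e)$ and the contact points on $F(e)$ of the triangles containing $e$. There are at most $Ct$ orbits of pairs consisting of an edge and one of its special points.

A *copy* of a geodesic segment $I$ is a segment $I'$ in the image of some edge, together with an isometry $I\to I'$ that moves each point by at most 1.

**Lemma 10.** *There is a number $\varrho\le P$ such that every segment $I$ in the image of an edge has a copy within distance $\varrho$ of a special point of the edge that carries the copy.*

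*Proof.* By Lemma 4(a) and Proposition 9(a), the images of at most $n_0\le2^P$ edges of $\widetilde T$ meet any given closed unit ball. Choose $3\le\varrho\le P$ with $2n_0e^{-\varrho}\le1$. Suppose the conclusion fails for $I$, and fix $m\in I$.

We build a set $\mathcal E$ of edges, each with a chosen copy $I_e$ of $I$. Start with $I$ and its edge. Let $e\in\mathcal E$, and take a triangle containing $e$. The segment $I_e$ lies between a vertex $v$ and the contact point of that triangle, at distance more than $\varrho$ from both. By (2), it is within $2e^{-\varrho}$ of the corresponding segment on the other side $e'$ through $v$. If $e'\notin\mathcal E$, add it, with this segment.

During the first $n_0$ additions the accumulated error is at most 1. So all the chosen segments are copies of $I$, and all their edges meet the closed unit ball about $m$. The process must therefore stop, with $|\mathcal E|\le n_0$.

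In the triangle just considered, (2) shows that the third side stays more than $\varrho-1\ge2$ away from $m$. It is not in $\mathcal E$. Hence every triangle has either no side or exactly two sides in $\mathcal E$. In other words, $\mathcal E$ is a cocycle modulo 2.

As $\widetilde T$ is simply connected, $\mathcal E$ is the set of edges joining some set $W$ of vertices to its complement. As $\widetilde T$ has one end and $\mathcal E$ is finite and nonempty, we may take $W$ finite and nonempty. Both ends of an edge of $\mathcal E$ map more than 2 away from $m$.

Choose $v\in W$ with $F(v)$ farthest from $m$, and put $g=\lambda(v)$. Then $d(go,m)>2$. Every vertex labelled $g$ is in $W$, since the tree edges are collapsed and do not belong to $\mathcal E$.

Consider an uncollapsed edge at one of these vertices. Either it ends in $W$, or it belongs to $\mathcal E$ and its image passes within 1 of $m$. In both cases its image contains a point other than $go$ that is no farther from $m$ than $go$ is. By the law of cosines, it leaves $go$ at an acute angle with the direction of $m$. Such edges exist because $X$ generates $\Gamma$. Their unit tangents cannot sum to zero, which contradicts the balancing condition. ∎

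For $z\in\mathbb H^3$ choose $g_z\in\Gamma$ equivariantly, with $g_b=1$ and $d(z,g_zb)\le\operatorname{diam}N$. Put
$$\langle z,z'\rangle=g_z^{-1}g_{z'}.$$
This is $\Gamma$-invariant, and $\langle z,z'\rangle\langle z',z''\rangle=\langle z,z''\rangle$. By Proposition 9 there is a number $P_0\le P$ such that $\langle z,z'\rangle$ is computed in $P_0$ lines over $S$ whenever $d(z,z')\le8\varrho$.

**Proposition 11.** *If $z,z'$ lie on the image of one edge of $\widetilde T$, then $\langle z,z'\rangle$ is cheap. Consequently $\lambda(\Delta)x\lambda(\Delta)^{-1}$ is cheap for all $\Delta\in\Omega$ and $x\in X$.*

*Proof.* A *$j$-query* asks for $\langle p,z\rangle$, where $p$ is a special point of an edge and $z$ is a point on the image of that edge with $d(p,z)\le2^j$. We construct programs $\Pi_j$ over $S$, each extending the last, such that any $j$-query can be answered by adding at most $q_j$ lines to $\Pi_j$.

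Let $j_0$ be least with $2^{j_0}\ge4\varrho$. Take $\Pi_{j_0}$ empty and $q_{j_0}=P_0$.

Now let $j>j_0$. Take one special point $p$ from each orbit. On each side of $p$, cut the part of the edge within $2^j$ of $p$ into at most four consecutive blocks of length at most $2^{j-2}$.

Let $I=[z_0,z_1]$ be a block, with $z_0$ the end nearer to $p$. Let $z\mapsto\bar z$ be the copy of $I$ given by Lemma 10, and let $\bar p$ be the nearby special point. Every $\bar z$ is within $2^{j-2}+\varrho\le2^{j-1}$ of $\bar p$. For $z\in I$ we have
$$\langle p,z\rangle=E_I\,\langle\bar p,\bar z\rangle\,\langle\bar z,z\rangle,\qquad\text{where}\quad E_I=\langle p,z_0\rangle\langle z_0,\bar z_0\rangle\langle\bar p,\bar z_0\rangle^{-1}.\tag{3}$$

Extend $\Pi_{j-1}$ to a program $\Pi_j$ that computes every $E_I$. On the first block $\langle p,z_0\rangle=1$. On each later block, $\langle p,z_0\rangle$ is obtained from (3) for the preceding block. Thus each block costs two $(j-1)$-queries and $2P_0+C$ further lines.

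Once $E_I$ is available, (3) answers a $j$-query using a single $(j-1)$-query. Hence
$$q_j\le q_{j-1}+P_0+2,\qquad |\Pi_j|\le|\Pi_{j-1}|+Ct\,(q_{j-1}+P_0).$$
By Lemma 4(a), there is a $J\le P$ for which $2^J$ exceeds every edge length. Both $q_J$ and $|\Pi_J|$ are polynomially bounded. Two $J$-queries from an end of the edge give $\langle z,z'\rangle$.

For the last assertion put $\lambda=\lambda(\Delta)$. The point $y\in B(b,1)$ lies in the straight tetrahedron $F(\Delta)$, and so within a universal distance of one of its edges. Since $\lambda o$ is a vertex of $F(\Delta)$, the element $h=\langle b,\lambda o\rangle=g_{\lambda o}$ is cheap.

The element $\langle\lambda o,\lambda xo\rangle$ is also cheap, and by equivariance it equals $h^{-1}(\lambda x\lambda^{-1})h$. ∎

**Theorem 12.** *There is an element $\lambda\in\Gamma$ such that $\lambda X\lambda^{-1}$ is computed by a program of size at most $P$ over $S$, and $\lambda^{-1}S\lambda$ is computed by a program of size at most $P$ over $X$.*

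*Proof.* By Proposition 8(a), some program of size $P$ over $X$ knows a stable partition. We first arrange that the action on $\mathcal Q$ factors through $\Gamma$.

Suppose that one of the cheap relators $r$ of Proposition 9(c) moves a class $A\in\mathcal Q$. Since $r=1$ in $\Gamma$, we have
$$\tau(A,r)=[\Delta_A,\Delta_{Ar}].$$
This offset costs at most $P$ lines. Merge $A$ with $Ar$, and pass again to a stable partition. After fewer than $K$ rounds all the relators act trivially. The program still has polynomial size, and now $\Gamma$ acts on $\mathcal Q$.

Fix $A_0\in\mathcal Q$, and put $\Delta_0=\Delta_{A_0}$ and $\lambda=\lambda(\Delta_0)$. For $x\in X^{\pm1}$ let $\hat x=\lambda x\lambda^{-1}$. These elements are cheap by Proposition 11, which proves the first assertion. So by Proposition 8(b) we can add all the elements $\tau(A,\hat x)$ and $\tau(A,s)$ to our program over $X$, at polynomial cost.

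Since $[\Delta_0,\hat x\Delta_0]=x$, we have
$$[\Delta_0,\Delta_{A\hat x}]=[\hat x\Delta_0,\hat x\Delta_{A\hat x}]=x^{-1}\,[\Delta_0,\Delta_A]\,\tau(A,\hat x).$$
The elements $\hat x$ generate $\Gamma$, and $|\mathcal Q|\le K$. So at most $K$ uses of this identity compute $[\Delta_0,\Delta_A]$ for every $A$ in the $\Gamma$-orbit of $A_0$. Finally, for $s\in S$,
$$\lambda^{-1}s\lambda=[\Delta_0,s\Delta_0]=\tau(A_0,s)\,[\Delta_0,\Delta_{A_0s}]^{-1}.\qquad∎$$

*Proof of Theorem 1(i).* Apply Theorem 12 to $T$, and also to $T'$ with the identity map of $N$. The set $S$ is the same in both cases. Let $\lambda,\lambda'$ be the resulting elements, let $X'$ be the generators of $T'$, and put $\mu=\lambda'^{-1}\lambda$.

Substituting one program into the other computes $\mu X\mu^{-1}$ over $X'$, and computes $\mu^{-1}X'\mu$ over $X$. These describe conjugation by $\mu$ and its inverse. ∎

We use two results on the problem of deciding whether a system of integer polynomial equations has a complex solution. This problem is in PSPACE [Ca]. Under GRH it is in the class AM [Ko], which is contained in $\Pi_2^p$ [BM].

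**Theorem 13.** *The homeomorphism problem for closed orientable hyperbolic 3-manifolds is in PSPACE, and under GRH it is in $\Sigma_2^p$.*

*Proof.* Let the triangulations $T,T'$ have generating sets $X,X'$. A *certificate* consists of two programs of size at most $P(t)$. One assigns a word in $X'$ to each element of $X$, and the other assigns a word in $X$ to each element of $X'$. It is *valid* if both assignments respect the relators and their two composites fix the generators.

A valid certificate gives an isomorphism of groups, and so a homeomorphism by [Mo]. Conversely, by Theorem 1(i), homeomorphic manifolds have a valid certificate.

Validity says that polynomially many programs of polynomial size evaluate to 1 in $\pi_1(T)$ or $\pi_1(T')$. Both groups embed in $SL_2(\mathbb C)$ [Cu]. A certificate is therefore invalid exactly when there are representations of the two groups in $SL_2(\mathbb C)$ under which one of these programs does not evaluate to the identity.

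This is the solvability of a polynomial system of polynomial size. Introduce a matrix of unknowns for each generator and for each program line. Impose determinant one, the relators, and the instructions of the programs, writing inverses as adjugates. Let $a_\nu$ run over the entries of the matrices $A-I$, where $A$ is an output that should be the identity. Add new unknowns $\xi_\nu$ and the equation $\sum_\nu \xi_\nu a_\nu=1$.

By [Ca], validity can be tested in polynomial space, and we can run through all certificates while reusing that space. Under GRH, validity is in $\Sigma_2^p$. The existential quantifier over certificates does not change this class. ∎

This proves Theorem 1(ii). Part (iii) follows by passing to branched covers, an idea that goes back to Kojima [Kj].

**Corollary 14.** *The equivalence problem for hyperbolic links is in PSPACE, and under GRH it is in $\Sigma_2^p$.*

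*Proof.* Let $L,L'$ have diagrams with at most $n$ crossings. Each link lies in the 1-skeleton of a triangulation of $S^3$ with $O(n)$ tetrahedra, which can be built in polynomial time [HLP]. Given an orientation of the link and a prime $p\ge5$, its $p$-fold cyclic branched cover $Y$ has a triangulation with $O(pn)$ tetrahedra.

By the orbifold theorem [BP], $Y$ is hyperbolic and the deck group acts by isometries. Volumes of hyperbolic 3-orbifolds have a positive lower bound [Me]. Hence $|\operatorname{Isom}(Y)|\le C_0pn$ for a universal constant $C_0$.

Choose a prime $p\ge5$ with $C_0n<p\le Cn$. Then $|\operatorname{Isom}(Y)|<p^2$, so the deck group is a Sylow $p$-subgroup.

Suppose that the covers of $L$ and $L'$ are homeomorphic for some orientations of the links. They are then isometric, and the two deck groups are conjugate by Sylow's theorem. The quotient orbifolds are isometric, so $(S^3,L)\cong(S^3,L')$. Conversely, a homeomorphism of pairs lifts to the covers for suitable orientations.

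It remains to include the orientations in the certificate and apply Theorem 13. ∎

*Remark 15 (What is missing for NP).* The certificates in Theorem 13 have polynomial size. The expensive step is to check that a given program represents the identity in $\pi_1(T)$, where $T$ is part of the input. If such identities have polynomial-time checkable proofs for closed hyperbolic $T$, then both problems are in NP. We do not know whether they do.

*Remark 16 (What the programs do not record).* Theorem 1(i) describes a homeomorphism through its action on $\pi_1$. That this determines the homeomorphism up to isotopy is the content of [G2] and [GMT]. Our argument does not construct the isotopy, and it gives no bound on the number of Pachner moves between $T$ and $T'$.
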